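\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\Dt}{\partial_t}
\newcommand{\eb}{\varepsilon}
\newcommand{\Cal}{\mathcal}

\begin{document}
\title[Spectral gaps and inertial manifolds in the plane]{Bounded spectral gaps and non-existence of inertial manifolds in planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth strictly convex planar domain in which the gaps between consecutive eigenvalues of the Laplacian are bounded. In this domain we find a reaction-diffusion system, with equal diffusion coefficients and Neumann boundary conditions, which has no inertial manifold. This answers in the negative the question of whether such manifolds always exist in two space dimensions. The domain comes from a billiard which is smoothly conjugate to a rigid rotation near an orbit of period two, so the $C^\infty$ version of a problem of Treschev is solved along the way.
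\end{abstract}
\maketitle

\section{Introduction}\label{s1}
A dissipative parabolic equation in a bounded domain usually has a global attractor of finite fractal dimension, and one would like to conclude that its limit dynamics is that of a system of ODEs. The dimension bound alone gives a reduced system which is merely H\"older continuous. The reduction is fully justified when the attractor lies on an \emph{inertial manifold} (IM), that is, on a finite-dimensional invariant Lipschitz graph which attracts all trajectories exponentially, see \cite{FST,Te,Z1,Z2}.

The basic model of this theory is the reaction-diffusion system
\begin{equation}\label{1.rds}
\Dt u=\Delta u+f(u),\qquad \partial_{\mathbf n}u\big|_{\partial\Omega}=0,
\end{equation}
in a smooth bounded domain $\Omega\subset\R^d$, with the phase space $H=L^2(\Omega,\R^m)$. We take the nonlinearity already cut off:
\begin{equation}\label{1.f}
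f\in C^\infty(\R^m,\R^m),\qquad f(u)=-u\ \text{ for large }|u|.
\end{equation}
Let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $-\Delta$ and let $L$ be the Lipschitz constant of $f(u)+u$. An IM exists if the spectral gap condition
\begin{equation}\label{1.gap}
\lambda_{n+1}-\lambda_n>2L
\end{equation}
holds for some $n$, see \cite{Mi,Z1}. Hence all systems \eqref{1.rds} in $\Omega$ have IMs provided that
\begin{equation}\label{1.large}
\sup_{n}\,(\lambda_{n+1}-\lambda_n)=\infty .
\end{equation}

Property \eqref{1.large} is always true for $d=1$. It fails for a cube of dimension $d\ge3$, and there \emph{normally hyperbolic} IMs may be absent. This was shown by Mallet-Paret, Sell and Shao \cite{MPSS} for $d=4$ and by Romanov \cite{Ro} for $d=3$. The plane is the borderline case, since the Weyl law makes the mean gap constant and everything depends on the fluctuations. For a square, \eqref{1.large} holds for arithmetic reasons \cite{Ri}. Scalar equations in arbitrary rectangles and in some triangles are covered by the spatial averaging method, see \cite{MPS,Kw,KLSZ}. For general planar domains two questions have remained open, see the surveys \cite{Z1,Z2}. Does \eqref{1.large} always hold? Does every system \eqref{1.rds} have an IM? As far as we know, no smooth planar domain violating \eqref{1.large} has been found before.

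The aim of this paper is to show that both answers are negative.

\begin{theorem}\label{Th1.gap}
There exists a bounded strictly convex domain $\Omega\subset\R^2$ with $C^\infty$ boundary such that
$$
\sup_n\,(\lambda_{n+1}-\lambda_n)<\infty
$$
both for the Dirichlet and for the Neumann Laplacian. It can be chosen arbitrarily close to a disc in the $C^2$ topology.
\end{theorem}

\begin{theorem}\label{Th1.main}
Let $\Omega$ be as in Theorem \ref{Th1.gap}. There exist $m$ and a nonlinearity \eqref{1.f} such that system \eqref{1.rds} has no IM. More precisely, its global attractor lies neither in a Lipschitz graph over a finite-dimensional subspace of $H$ nor in a finite-dimensional $C^1$ submanifold of $H$. Moreover, the attractor contains two trajectories such that $u_1(t)\ne u_2(t)$ for all $t$ and
\begin{equation}\label{1.super}
\lim_{t\to+\infty}t^{-1}\log\|u_1(t)-u_2(t)\|_H=-\infty .
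\end{equation}
If $f$ is allowed to depend smoothly on $x$, one can take $m=4$.
\end{theorem}

The obstruction sits on the attractor, so no other choice of the cut-off removes it. The dimension $d=2$ is the lowest possible.

We pass from Theorem \ref{Th1.gap} to Theorem \ref{Th1.main} by means of the idea which Kostianko and Zelik \cite{KZ} use to prove that their gap conditions for operators with Jordan cells are sharp. Their perturbation has two parts. The first has a fixed size, acts by one and the same $2\times2$ matrix on two neighbouring Fourier modes, and makes two eigenvalues collide. The second couples the colliding modes and may be arbitrarily small. Such abstract perturbations are non-local and are not admissible in \eqref{1.rds}. However, only the small part has to distinguish between the eigenfunctions. We make this part local using the null controllability of the heat equation, and its smallness absorbs the cost of the control, however large. Repeating the coupling for all $n$ gives \eqref{1.super}. Cascades of this kind go back to Pli\'s \cite{Pl} and Meshkov \cite{Me}. They were brought to the theory of IMs by Eden, Kalantarov and Zelik \cite{EKZ} for abstract equations, and were used in \cite{KZ1} for systems with advection.

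To prove Theorem \ref{Th1.gap}, we need a positive proportion of the eigenvalues to be distributed rigidly. We obtain this from a billiard which, near an orbit of period two, is \emph{exactly} conjugate to an irrational rotation. The question of whether such billiards exist is due to Treschev \cite{Tr}, who found them as formal power series and gave numerical evidence of convergence. Wang and Zhang \cite{WZ} proved by a KAM-type iteration that these formal series are of Gevrey class. We start from the same functional equation and solve it in $C^\infty$. The new point is that, on a real disc, the resonant part of the linearized equation is an Abel integral equation with a tame inverse. The convergence of Treschev's series is not addressed.

The paper is organized as follows. Section \ref{s2} contains examples which explain what kind of domain we need. The billiard is constructed in Section \ref{s3}, which is the core of the work. In Section \ref{s4} we build quasimodes and prove Theorem \ref{Th1.gap}. Theorem \ref{Th1.main} is proved in Section \ref{s5}.

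\section{Examples of two-dimensional spectra}\label{s2}
In this section we compare several spectra and fix the notation for the billiard.

\begin{example}\label{Ex2.square}
The Neumann eigenvalues of the square $(0,\pi)^2$ are the numbers $j^2+n^2$. The integers of this form have density zero, so \eqref{1.large} holds, with gaps of size at least $c\log\lambda$, see \cite{Ri}.
\end{example}

The picture changes if $\sqrt\lambda$ is a \emph{linear} function of the quantum numbers. Throughout the paper, $\alpha\in(0,\pi)$ is such that
\begin{equation}\label{2.dio}
|e^{ij\alpha}-1|\ge c/|j|,\qquad j\in\mathbb Z\setminus\{0\},
\end{equation}
for some $c>0$. This holds whenever $\alpha/2\pi$ is a quadratic irrational, so such angles are dense.

\begin{lemma}\label{Lem2.dense}
Let $\rho>0$. For every large $\lambda$ there are integers $j$ and $n\ge0$ such that the number
\begin{equation}\label{2.k}
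k=2\pi j+\alpha\left(n+\tfrac12\right)\quad\text{satisfies}\quad 2n+1\le\rho k
\end{equation}
and $|k^2-\lambda|\le C$, where $C$ does not depend on $\lambda$.
\end{lemma}
\begin{proof}
Let $N$ be the integer part of $\rho\sqrt\lambda/4$. By the Dirichlet theorem, there are coprime $p$ and $q$ with $1\le q\le N$ and $|q\alpha/2\pi-p|\le1/N$. Then $q\ge cN/2\pi$ by \eqref{2.dio}. For $0\le n<q$ the number $n\alpha/2\pi$ is within $1/N$ of $np/q$, and these fractions run over all multiples of $1/q$ modulo $1$. So we can choose $n<N$ and $j$ with $|k-\sqrt\lambda|\le C/N$. Both assertions follow.
\end{proof}

\begin{example}\label{Ex2.lune}
The Neumann eigenvalues of a spherical lune of angle $\pi/\beta$ are $(j+\beta n+\frac12)^2-\frac14$ with $j,n\ge0$. If $\beta>1$ is a quadratic irrational, the above argument shows that the gaps are bounded. Here the linearity comes from the curvature of the sphere. In the plane it has to be produced by the boundary alone.
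\end{example}

\begin{example}\label{Ex2.mirror}
Let $g$ be a smooth even function near zero with $g(0)=\frac12$, and consider two mirrors $y=\pm g(x)$. The segment $I=\{0\}\times[-\frac12,\frac12]$ is a billiard orbit of period two. A nearby ray with direction $(\sin\vartheta,\cos\vartheta)$ goes from $(x,-g(x))$ to $(x',g(x'))$, and the length of this chord is
$$
\ell(x,x')=\sqrt{(x-x')^2+(g(x)+g(x'))^2}.
$$
Its tangential momenta at the two ends are
\begin{equation}\label{2.p}
p=-\partial_x\ell=\sin\vartheta-g'(x)\cos\vartheta,\quad
p'=\partial_{x'}\ell=\sin\vartheta+g'(x')\cos\vartheta .
\end{equation}
This defines an area preserving map $T:(x,p)\mapsto(x',p')$ near the origin. By symmetry, the return map of the billiard is $T^2$.

If $g''(0)=\cos\alpha-1$, the eigenvalues of $DT(0)$ are $e^{\pm i\alpha}$, and the classical bouncing ball asymptotics \cite{BB} give eigenvalues with $\sqrt\lambda\approx\pi j+\alpha(n+\frac12)$ for fixed $n$ and $j\to\infty$. But Lemma \ref{Lem2.dense} requires $n$ to be comparable with $j$. In that range any dependence of the rotation angle of $T$ on the amplitude (the twist) adds a non-linear function of $n/j$ multiplied by $j$. This suggests removing the twist in a whole neighbourhood of the origin.
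\end{example}

\section{A billiard without twist}\label{s3}
We write $z=\xi+i\eta=re^{i\theta}$ and $Rz:=e^{-i\alpha}z$. The goal of this section is the following result.

\begin{theorem}\label{Th3.bil}
Let $\alpha\in(0,\pi)$ satisfy \eqref{2.dio}. There exist an even $C^\infty$ function $g$ with $g(0)=\frac12$, $g''(0)=\cos\alpha-1$, and a local $C^\infty$ diffeomorphism $K$ of the plane with $K(0)=0$, $\det DK=1$, such that
\begin{equation}\label{3.conj}
T\circ K=K\circ R
\end{equation}
in a neighbourhood of the origin.
\end{theorem}

We use the Nash--Moser theorem in the language of Hamilton \cite{Ha}. Let $\|\cdot\|_n$ denote the $C^n$ norm. A continuous map $P$ is \emph{tame} if locally $\|P(v)\|_n\le C_n(1+\|v\|_{n+n_0})$ for all $n$ and a fixed $n_0$. It is \emph{smooth tame} if it is smooth and is tame together with all its derivatives. The spaces of smooth functions on a segment or a closed disc are tame, and so are the ranges of tame projectors in them. Non-linear differential operators, composition and inversion of diffeomorphisms are smooth tame, see \cite[Part II]{Ha}. (For the last two operations on a disc, one first extends the functions to a torus by a tame linear extension operator.) We need the following version of the theorem, which goes back to Zehnder \cite{Ze}.

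\begin{theorem}[{\cite[Part III, Theorem 3.3.1]{Ha}}]\label{Th3.NM}
Let $\Cal E(\delta,v)$ be a smooth tame map between tame spaces, defined near a point $(0,v_0)$ where it vanishes. Assume that near this point there are smooth tame maps $V(\delta,v)h$, linear in $h$, and $B(\delta,v)\{e,h\}$, bilinear in $(e,h)$, such that
\begin{equation}\label{3.app}
D_v\Cal E(\delta,v)\,V(\delta,v)h=h+B(\delta,v)\{\Cal E(\delta,v),h\}.
\end{equation}
Then for all small $\delta$ the equation $\Cal E(\delta,v)=0$ has a solution $v$ near $v_0$.
\end{theorem}

Let $\DD$ be the closed unit disc. We work in the following tame spaces of real functions:
\begin{gather*}
\Cal Q=\{q\in C^\infty[-1,1]:\ q\text{ is even}\},\qquad \Cal Q_0=\{q\in\Cal Q:\ q(0)=0\},\\
\Cal X=\{\psi\in C^\infty(\DD):\ \psi(\bar z)=\psi(z)=-\psi(-z)\},\qquad
\Cal X_0=\{\psi\in\Cal X:\ \psi|_{\eta=0}=0\}.
\end{gather*}
For a function or a vector field $F$ on $\DD$, let $F_\gamma$ be its pull-back under $z\mapsto e^{i\gamma}z$, and let $F^\pm:=F_{\mp\alpha}$ be its pull-backs under $R^{\pm1}$. We set
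$$
\widehat F_j=\frac1{2\pi}\int_0^{2\pi}e^{-ij\gamma}F_\gamma\,d\gamma,\qquad [F]=\widehat F_0,\qquad
\Cal CF=\sum_{j\ne0}\frac{\widehat F_j}{e^{-ij\alpha}-1}.
$$
Since $\|\widehat F_j\|_n\le C_n|j|^{-3}\|F\|_{n+3}$, condition \eqref{2.dio} gives
\begin{equation}\label{3.coh}
\|\Cal CF\|_n\le C_n\|F\|_{n+3},\qquad (\Cal CF)^+-\Cal CF=\Cal C(F^+-F)=F-[F].
\end{equation}
A radial function is identified with its restriction to the real diameter, which belongs to $\Cal Q$.

We begin with the integral equation which will determine the correction of the mirror.

\begin{lemma}\label{Lem3.abel}
Let $\phi\in\xi+\Cal X_0$, let $\mu\in C^\infty(\DD)$ be even in $\xi$ and in $\eta$, and let $(\phi,\mu)$ be close enough to $(\xi,-2)$. Then $|\phi|\le r$, and for every $\kappa\in\Cal Q$ the equation
\begin{equation}\label{3.abel}
[\mu\,s(\phi)]=\kappa
\end{equation}
has a unique solution $s\in\Cal Q$. The map $(\phi,\mu,\kappa)\mapsto s$ is smooth tame. In addition, the linear map $\kappa\mapsto\kappa(|z|)$ is tame from $\Cal Q$ to $C^\infty(\DD)$.
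\end{lemma}
\begin{proof}
The function $r^2-\phi^2$ is even in $\eta$ and vanishes for $\eta=0$. By the Taylor formula, it equals $\eta^2\nu^2$, where $\nu$ is close to $1$, is even in both variables and is a smooth tame function of $\phi$. So $|\phi|\le r$. The map $\Psi:=\phi+i\eta\nu$ is close to the identity and $|\Psi|=r$. Hence it is a diffeomorphism of $\DD$ which preserves every circle $r=\mathrm{const}$, and its angular derivative is $\det D\Psi$. Changing the variable on each circle, we rewrite \eqref{3.abel} as
\begin{equation}\label{3.abel1}
[\tilde\mu\,s(\xi)]=\kappa,\qquad \tilde\mu:=(\mu/\det D\Psi)\circ\Psi^{-1}.
\end{equation}
The function $\tilde\mu$ is even in both variables, so $\partial_\eta\tilde\mu=\eta\hat\mu$ with a smooth $\hat\mu$.

Let $\langle\cdot\rangle$ denote the mean over $\omega$ in the unit sphere of $\R^3$, and put
$$
\Cal S\kappa(x):=\frac d{dx}\Big(x\Big\langle\kappa\big(x\sqrt{\omega_1^2+\omega_2^2}\big)\Big\rangle\Big).
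$$
This operator acts in $\Cal Q$ and loses one derivative. For $x>0$ the expression being differentiated is the Abel integral $\int_0^x\kappa(r)(x^2-r^2)^{-1/2}r\,dr$, so $\Cal S$ is injective. If $\kappa$ is the left-hand side of \eqref{3.abel1}, the same expression equals
$$
x\big\langle\tilde\mu(x\omega_1,x\omega_2)s(x\omega_1)\big\rangle=
\int_0^x s(t)\,\frac1{2\pi}\int_0^{2\pi}\tilde\mu\big(t,\sqrt{x^2-t^2}\cos\gamma\big)\,d\gamma\,dt,
$$
because $\omega_1$ is uniformly distributed on $[-1,1]$. Differentiating in $x$, we see that \eqref{3.abel1} is equivalent to
\begin{equation}\label{3.second}
s+\Cal Ms=\kappa_1:=\frac{\Cal S\kappa}{\tilde\mu(\cdot,0)},\qquad \Cal Ms(x):=\langle M(x,\omega)s(x\omega_1)\rangle,
\end{equation}
where
$$
M(x,\omega)=\frac{x^2\omega_2^2}{\omega_2^2+\omega_3^2}\,\frac{\hat\mu(x\omega_1,x\omega_2)}{\tilde\mu(x,0)}.
$$
For $\tilde\mu=1$ this equivalence says that $\kappa(|z|)=[(\Cal S\kappa)(\xi)]$, which proves the last assertion of the lemma.

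Write $\|M\|_n:=\sup_\omega\|M(\cdot,\omega)\|_n$. Since $M=0$ for $(\phi,\mu)=(\xi,-2)$, we may assume that $\|M\|_1\le\frac12$. Then $\|\Cal Ms\|_0\le\frac12\|s\|_0$, and for $n\ge1$ the Leibniz rule and interpolation give
$$
\|(\Cal Ms)^{(n)}\|_0\le\tfrac12\|s^{(n)}\|_0+C_n\big(\|s\|_{n-1}+\|M\|_n\|s\|_0\big).
$$
Thus $\Cal M$ is a contraction in $C^n$ for the norm $\sum_{j\le n}\eb^j\|s^{(j)}\|_0$ with small $\eb$, and \eqref{3.second} has a unique solution $s\in\Cal Q$. By induction, the same inequalities yield
$$
\|s\|_n\le C_n\big(\|\kappa_1\|_n+\|M\|_n\|\kappa_1\|_0\big).
$$
So the family of inverses is tame. It is continuous by the resolvent identity, and therefore smooth tame by \cite[Part II, Theorem 3.1.1]{Ha}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th3.bil}]
\emph{Step 1. The equation.} We look for the mirror in the form $g(\sqrt\delta x)=\frac12-\delta q(x)$ with $q\in\Cal Q_0$. Then $\ell(\sqrt\delta x,\sqrt\delta x')=1+\delta\Lambda(x,x')$, where
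$$
\Lambda(x,x')=G\big(\delta,x-x',q(x)+q(x')\big),\quad
G(\delta,t,\sigma)=\frac{t^2-2\sigma+\delta\sigma^2}{1+\sqrt{\delta t^2+(1-\delta\sigma)^2}}.
$$
The function $G$ is smooth across $\delta=0$, and $G(0,t,\sigma)=t^2/2-\sigma$. Note that $\Lambda(x,x')=\Lambda(x',x)=\Lambda(-x,-x')$. Denoting the partial derivatives of $\Lambda$ by subscripts, we set
\begin{equation}\label{3.E}
\Cal E(\delta,q,\phi):=\Lambda_1(\phi,\phi^+)+\Lambda_1(\phi,\phi^-),\qquad \phi\in\xi+\Cal X_0 .
\end{equation}
The equation $\Cal E=0$ is the reflection law for three consecutive impacts with rescaled abscissae $\phi^-,\phi,\phi^+$. For $\phi$ near $\xi$ we have $|\phi|\le1$, so $\Cal E$ is well defined and smooth tame. It takes values in $\Cal X$, since the map $z\mapsto\bar z$ interchanges $\phi^+$ and $\phi^-$. For $\delta=0$ it equals $2\phi-\phi^+-\phi^--2q'(\phi)$, and so it vanishes at the base point
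$$
\delta=0,\qquad q=\tfrac12(1-\cos\alpha)x^2,\qquad \phi=\xi .
$$
We verify \eqref{3.app} near this point, with $v=(q,\phi)$. Fix $h\in\Cal X$.

\emph{Step 2. Variation of the mirror.} A variation $s$ of $q$ produces the variation $\dot\Lambda(x,x')=Z(x,x')(s(x)+s(x'))$ of $\Lambda$, where $Z$ stands for $\partial_\sigma G$ taken at the same arguments as $G$. Thus
$$
D_q\Cal E\,s=\dot\Lambda_1(\phi,\phi^+)+\dot\Lambda_1(\phi,\phi^-).
$$
The functions $Z$ and $\dot\Lambda$ are symmetric, and $[F^\pm]=[F]$. Therefore
\begin{equation}\label{3.var}
\big[r\phi_r\,D_q\Cal E\,s\big]=r\partial_r\big[\dot\Lambda(\phi,\phi^+)\big]=r\partial_r\big[\mu\,s(\phi)\big],
\end{equation}
where $\mu:=Z(\phi,\phi^+)+Z(\phi,\phi^-)$ is even in both variables and equals $-2$ at the base point. The function $[hr\phi_r]\in\Cal Q$ vanishes at zero, so
$$
\kappa(x):=\int_0^x[hr\phi_r](t)\,\frac{dt}t
$$
belongs to $\Cal Q_0$. Let $s$ be the solution of \eqref{3.abel} with this $\kappa$. Then $s(0)=0$, and \eqref{3.var} shows that
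\begin{equation}\label{3.orth}
h_1:=h-D_q\Cal E\,s\in\Cal X\quad\text{satisfies}\quad[h_1r\phi_r]=0 .
\end{equation}

\emph{Step 3. Variation of $\phi$.} The derivative of $\Cal E$ in $\phi$ is
$$
J\psi=c_0\psi+c_+\psi^++c_-\psi^-,
$$
where $c_\pm=\Lambda_{12}(\phi,\phi^\pm)$ and $c_0=\Lambda_{11}(\phi,\phi^+)+\Lambda_{11}(\phi,\phi^-)$. As is customary in KAM theory (compare \cite{LM}), we look for $\psi$ as the derivative $X\phi$ of $\phi$ along a vector field $X$. The chain rule gives $X\Cal E=c_0X\phi+c_+X(\phi^+)+c_-X(\phi^-)$, and $(X\phi)^\pm=X^\pm(\phi^\pm)$. Hence
\begin{equation}\label{3.J}
J(X\phi)=X\Cal E+c_+Y(\phi^+)-c_-(Y\phi)^-,\qquad Y:=X^+-X .
\end{equation}
Let $\{\phi,\cdot\}:=\phi_\xi\partial_\eta-\phi_\eta\partial_\xi$ and $W:=c_+\{\phi,\phi^+\}$. At the base point $W=-\sin\alpha$, so $W<0$ near it. Since $(c_+)^-=c_-$, we have
$$
\{\phi,\Cal E\}=c_+\{\phi,\phi^+\}+c_-\{\phi,\phi^-\}=W-W^-,
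$$
and by \eqref{3.coh}
\begin{equation}\label{3.W}
W-[W]=\Cal C\big(\{\phi,\Cal E\}^+\big).
\end{equation}

Now take $Y:=h_1[W]^{-1}\{\phi,\cdot\}$. Its scalar products with the rotation invariant fields $(\xi,\eta)$ and $(-\eta,\xi)$ are $-h_1\phi_\theta/[W]$ and $h_1r\phi_r/[W]$. The first has zero mean on every circle because it is odd in $\eta$, and the second because of \eqref{3.orth}. Thus $[Y]=0$, and $X:=\Cal CY$ solves $X^+-X=Y$. Since $Y\phi=0$, formulas \eqref{3.J} and \eqref{3.W} give
\begin{equation}\label{3.JX}
J(X\phi)=h_1+X\Cal E+h_1[W]^{-1}\Cal C\big(\{\phi,\Cal E\}^+\big).
\end{equation}

It remains to bring $X\phi$ into $\Cal X_0$. Let $\Pi$ be the projector onto $\Cal X$ which takes the part of a function that is odd in $\xi$ and even in $\eta$. The operator $J$ commutes with the substitutions $z\mapsto\bar z$ and $z\mapsto-z$, and so with $\Pi$. Put
$$
\psi_1:=\Pi(X\phi),\qquad \beta(\xi):=\psi_1(\xi,0)/\xi\in\Cal Q,\qquad X_0:=\beta(|z|)\,r\partial_r .
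$$
Then $\psi:=\psi_1-X_0\phi\in\Cal X_0$, because $\phi(\xi,0)=\xi$. The field $X_0$ is rotation invariant, so $J(X_0\phi)=X_0\Cal E$ by \eqref{3.J}. Together with \eqref{3.JX} this gives \eqref{3.app} with $Vh:=(s,\psi)$ and
$$
B\{e,h\}:=\Pi\Big(Xe+h_1[W]^{-1}\Cal C\big(\{\phi,e\}^+\big)\Big)-X_0e .
$$
Here $s$, $h_1$, $X$ and $X_0$ are linear in $h$. By Lemma \ref{Lem3.abel} and \eqref{3.coh}, they are smooth tame functions of $(\delta,q,\phi,h)$. So Theorem \ref{Th3.NM} applies.

\emph{Step 4. The conjugacy.} Fix a small $\delta>0$ and a solution $(q,\phi)$ of $\Cal E=0$. Put $K_0:=\sqrt\delta\,\big(\phi,-\Lambda_1(\phi,\phi^+)\big)$. By \eqref{2.p} and the equation $\Cal E^+=0$,
$$
T\circ K_0=\sqrt\delta\,\big(\phi^+,\Lambda_2(\phi,\phi^+)\big)=K_0\circ R .
$$
We have $K_0(0)=0$ and $\det DK_0=-\delta W>0$. This Jacobian is radial by \eqref{3.W}. The map
$$
\Theta(z):=z\Big(-2\delta\int_0^1W(tz)\,t\,dt\Big)^{1/2}
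$$
has the same Jacobian and commutes with $R$. Hence $K:=K_0\circ\Theta^{-1}$ preserves area and satisfies \eqref{3.conj}. Finally, the trace of $DT(0)$ is $2+2g''(0)$, and by \eqref{3.conj} it equals $2\cos\alpha$. The theorem is proved.
\end{proof}

\section{Key estimate for the Laplacian}\label{s4}
We now show that the squares of the numbers \eqref{2.k} lie at a bounded distance from the spectrum. Constructing quasimodes from invariant curves is classical, see \cite{BB,CdV,La}. We give a direct proof, since we need uniformity in the whole range $2n+1\le\rho k$.

\begin{prop}\label{Prop4.qm}
Let $g$ be given by Theorem \ref{Th3.bil}, and let $\Omega$ be a smooth bounded planar domain which coincides with $\{|y|<g(x)\}$ near the segment $I$. There exist $\rho,C>0$ such that, for every large $k$ satisfying \eqref{2.k}, both the Dirichlet and the Neumann Laplacian in $\Omega$ have an eigenvalue in $[k^2-C,k^2+C]$.
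\end{prop}
\begin{proof}
By the spectral theorem, it suffices to find a smooth $u\ne0$ which satisfies the boundary condition and the estimate $\|(\Delta+k^2)u\|_{L^2}\le C\|u\|_{L^2}$.

\emph{Step 1. The phase.} We label the rays of Example \ref{Ex2.mirror} by $(\xi,\eta)=K^{-1}(x,p)$. The map $K$ may be composed on the right with any rotation without affecting \eqref{3.conj}. So we may assume that the angle of a ray satisfies $\partial\vartheta/\partial\eta=0$ and $\partial\vartheta/\partial\xi>0$ at the origin. Then, for each small $\xi$, the rays with varying $\eta$ foliate a neighbourhood of $I$. From now on, $\eta$ and $\vartheta$ are regarded as smooth functions of $(x,y,\xi)$, where $(x,y)$ is a point of the ray. They are defined near $I\times\{0\}$, and $\vartheta_\xi>0$ there.

If $x_-$ is the abscissa of the lower end of the ray and $t$ is the distance from that end, then $\sin\vartheta\,dx+\cos\vartheta\,dy=p\,dx_-+dt$. Since $dp\wedge dx_-=d\eta\wedge d\xi$, there is a function $S(x,y,\xi)$ such that
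$$
dS=\sin\vartheta\,dx+\cos\vartheta\,dy-\eta\,d\xi,\qquad S(0,y,0)=y .
$$
With $\nabla$ acting in $(x,y)$, we have $\vartheta_\xi\nabla S=(-S_{y\xi},S_{x\xi})$. Hence
\begin{equation}\label{4.eik}
|\nabla S|=1,\qquad \operatorname{div}(\vartheta_\xi\nabla S)=0,\qquad S_{x\xi}>0 .
\end{equation}
By \eqref{2.p}, the traces $S^\pm(x,\xi):=S(x,\pm g(x),\xi)$ generate the maps $K$ and $TK=KR$:
\begin{equation}\label{4.gen}
K(\xi,-S^-_\xi)=(x,S^-_x),\qquad KR(\xi,-S^+_\xi)=(x,S^+_x).
\end{equation}
The derivatives $D_\pm:=\partial_y\mp g'(x)\partial_x$ are normal to the mirrors. On the corresponding mirror, $S^\pm_x=\sin\vartheta\pm g'\cos\vartheta$ and $D_\pm S=\cos\vartheta\mp g'\sin\vartheta$. Therefore
\begin{equation}\label{4.N}
D_\pm S=N(x,S^\pm_x),\qquad S^\pm_{x\xi}=\vartheta_\xi\,N(x,S^\pm_x),
\end{equation}
with one and the same function $N(x,p):=\sqrt{1+g'(x)^2-p^2}$.

The rotation $R$ is generated by
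$$
Q(\xi,\xi')=\frac{(\xi^2+\xi'^2)\cos\alpha-2\xi\xi'}{2\sin\alpha},\qquad R(\xi',-Q_{\xi'})=(\xi,Q_\xi).
$$
Put $\Phi(x,\xi,\xi'):=S^-(x,\xi)+Q(\xi,\xi')$, and let $\xi_c(x,\xi')$ be the first coordinate of $R(\xi',-S^+_\xi(x,\xi'))$. By \eqref{4.gen}, at $\xi=\xi_c$ we have
$$
\Phi_\xi=0,\qquad \Phi_x=S^+_x(x,\xi'),\qquad \Phi_{\xi'}=S^+_\xi(x,\xi').
$$
We use $S^\pm(0,0)=\pm\frac12$ and differentiate the first two relations in $\xi'$. This gives, at $\xi=\xi_c$,
\begin{equation}\label{4.crit}
\Phi=S^+-1,\qquad S^-_x=S^+_x,\qquad \frac{S^-_{x\xi}}{\Phi_{\xi\xi}\sin\alpha}=S^+_{x\xi},
\end{equation}
where $S^-$ is taken at $(x,\xi_c)$ and $S^+$ at $(x,\xi')$. In particular, $\Phi_{\xi\xi}>0$ near the origin.

We fix three small constants. First, $\xi_0$ is such that all of the above holds, together with $\cos\vartheta\ge\frac12$, for $|x|,|\xi|\le\xi_0$. Next, $x_0<\xi_0$ is such that $|\xi_c|<\xi_0/4$ for $|x|,|\xi'|\le x_0$, and such that $\Omega$ has the prescribed form near $\{|x|\le x_0,\ |y|\le g(x)\}$. Finally, $\rho$ is such that $|x|,|\xi|<x_0/2$ on all chords with $\xi^2+\eta^2\le2\rho$.

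\emph{Step 2. Oscillatory integrals.} Let $H_n$ be the real $L^2$-normalized Hermite function which solves
$$
PH_n=0,\qquad P:=-k^{-2}\partial_\xi^2+\xi^2-E,\qquad E:=(2n+1)/k\le\rho .
$$
By a \emph{symbol} we mean a function $b(x,y,\xi)$, or $b(x,\xi)$, which is supported in $|x|\le x_0$, $|\xi|\le\xi_0$ and is bounded in every $C^j$ uniformly in $k$. For $|y|\le g(x)$ we set
$$
\Cal I[b](x,y):=k^{1/2}\int e^{ikS(x,y,\xi)}b(x,y,\xi)H_n(\xi)\,d\xi .
$$
The following facts hold uniformly in $n$.

(a) We have $\|\Cal I[b]\|_{L^2}\le C$. This is H\"ormander's $L^2$ bound \cite{Ho} for oscillatory integral operators with $S_{x\xi}\ne0$, applied for each $y$.

(b) If $b=0$ for $|x|,|\xi|\le x_0/2$, then $\Cal I[b]=O(k^{-\infty})$ in every $C^j$. Indeed, $\sigma:=\xi^2+S_\xi^2-E\ge\rho$ on the support of $b$, and $P(e^{ikS}b/\sigma)=e^{ikS}(b+k^{-1}b')$ for a symbol $b'$ with no larger support. As $PH_n=0$, we get $\Cal I[b]=-k^{-1}\Cal I[b']$, and we iterate.

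(c) The functions $H_n$ are $O(k^{-\infty})$ microlocally outside the disc $\xi^2+\eta^2\le\rho$, because $P$ is elliptic there, see \cite{Zw}. In particular, their $L^2$ norms over $\{|\xi|\ge x_0/2\}$ are $O(k^{-\infty})$.

Let $\chi\in C_0^\infty(-1,1)$ be even, non-negative and equal to $1$ on $[-\frac12,\frac12]$. We take
$$
v:=\Cal I[b_0+k^{-1}b_1],\qquad b_0:=\vartheta_\xi^{1/2}\chi(x/x_0)\chi(\xi/\xi_0),
$$
where the symbol $b_1$ will be chosen below. By \eqref{4.eik},
$$
(\Delta+k^2)\Cal I[b]=\Cal I\big[ik(2\nabla S\cdot\nabla b+b\,\Delta S)+\Delta b\big],
$$
and for $b=b_0$ the coefficient of $k$ vanishes when $|x|\le x_0/2$. So (a) and (b) give, for any symbol $b_1$,
\begin{equation}\label{4.res}
\|(\Delta+k^2)v\|_{L^2}\le C .
\end{equation}

\emph{Step 3. The boundary condition.} In the Dirichlet case we put
$$
u(x,y):=v(x,y)-v(x,-y),\qquad \Gamma_\pm v:=v\big|_{y=\pm g(x)},\qquad \epsilon:=-\tfrac12,
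$$
and in the Neumann case
$$
u(x,y):=v(x,y)+v(x,-y),\qquad \Gamma_\pm v:=(ik)^{-1}D_\pm v\big|_{y=\pm g(x)},\qquad \epsilon:=\tfrac12 .
$$
We extend $u$ by zero to the rest of $\Omega$. In both cases the boundary condition for $u$ reads $\Gamma_+v=\Gamma_-v$. By \eqref{4.N},
\begin{equation}\label{4.tr}
\begin{gathered}
\Gamma_\pm\Cal I[b_0]=k^{1/2}\int e^{ikS^\pm}\big(a_\pm+k^{-1}\beta_\pm\big)H_n\,d\xi,\\
a_\pm=(S^\pm_{x\xi})^{1/2}N(x,S^\pm_x)^{\epsilon}\,\chi(x/x_0)\chi(\xi/\xi_0),
\end{gathered}
\end{equation}
where $\beta_\pm(x,\xi)$ are symbols. Into the integral for $\Gamma_-$ we substitute the Mehler formula
$$
H_n(\xi)=e^{i\alpha(n+1/2)}\Big(\frac k{2\pi i\sin\alpha}\Big)^{1/2}\int e^{ikQ(\xi,\xi')}H_n(\xi')\,d\xi' .
$$
By (c), inserting the factor $\chi(\xi'/x_0)$ here costs $O(k^{-\infty})$. We then integrate in $\xi$ by stationary phase. The phase $\Phi$ is strictly convex in $\xi$, its critical point is $\xi_c$, and $\chi(\xi_c/\xi_0)=1$. Hence the resulting phase is $S^+-1$ and the leading amplitude is
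$$
a_-(x,\xi_c)\,(\Phi_{\xi\xi}\sin\alpha)^{-1/2}\chi(\xi'/x_0).
$$
By \eqref{4.crit}, this amplitude coincides with $a_+(x,\xi')$ for $|\xi'|\le x_0/2$. The remaining values of $\xi'$ contribute $O(k^{-\infty})$ by (c). The constant factor $e^{i\alpha(n+1/2)-ik}$ equals $1$ by \eqref{2.k}. Thus
$$
\Gamma_-\Cal I[b_0]-\Gamma_+\Cal I[b_0]=k^{-1/2}\int e^{ikS^+}\beta H_n\,d\xi+O(k^{-\infty})
$$
in every $C^j$, for some symbol $\beta(x,\xi)$.

Let $\chi_1(y)$ be a smooth function which vanishes for $y\le0$ and equals $1$ near the upper mirror. In the Dirichlet case we take $b_1:=\chi_1\beta$. In the Neumann case we take
$$
b_1:=\chi_1\Big(\tilde\beta-\frac{y-g(x)}{1+g'(x)^2}D_+\tilde\beta\Big),\qquad \tilde\beta:=\frac\beta{N(x,S^+_x)},
$$
so that $D_+b_1=0$ on the upper mirror. In both cases $\Gamma_-\Cal I[b_1]=0$ and $\Gamma_+\Cal I[b_1]=k^{1/2}\int e^{ikS^+}\beta H_n\,d\xi$. Hence $u$ satisfies the boundary condition up to $O(k^{-\infty})$ in every $C^j$. After subtracting a smooth function of that size, it satisfies the condition exactly.

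\emph{Step 4. The lower bound.} In view of \eqref{4.res}, it remains to check that $\|u\|_{L^2}\ge c>0$. The $y$-derivative of $S(x,y,\xi)-S(x,-y,\xi')$ is at least $1$. So integration by parts in $y$ removes the cross term:
$$
\int\chi(4y)|u|^2\,dx\,dy=2\int\chi(4y)|v|^2\,dx\,dy+O(k^{-\infty}).
$$
For $|y|\le\frac14$, write $\Cal I[b_0](\cdot,y)=A_yH_n$, where $A_y$ is the integral operator with the kernel $k^{1/2}e^{ikS}b_0$. Since $S_{x\xi}\ne0$, the operator $A_y^*A_y$ is a semiclassical pseudodifferential operator with the parameter $1/k$. Its principal symbol at the point $(\xi,-S_\xi)$ is $2\pi b_0^2/S_{x\xi}$, see \cite{Zw}. On the disc $\xi^2+\eta^2\le2\rho$ this symbol equals $2\pi/\cos\vartheta$. By (c) and the G\aa rding inequality, $\|A_yH_n\|^2_{L^2}\ge2\pi-o(1)$ uniformly in $y$ and $n$. The term with $b_1$ is $O(1/k)$ by (a), and the proposition is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1.gap}]
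The disc of diameter $1$ is $\{|y|<g_0(x)\}$ with $g_0(x)=(\frac14-x^2)^{1/2}$. Choose $\alpha$ close to $\pi$ which satisfies \eqref{2.dio}, and take $g$ from Theorem \ref{Th3.bil}. The difference $g-g_0$ vanishes at zero together with its first derivative, and its second derivative there is $1+\cos\alpha$. So, for small $\eb>0$, the function
$$
\tilde g:=g_0+\chi(x/\eb)(g-g_0)
$$
satisfies $\|\tilde g-g_0\|_{C^2}\le C(1+\cos\alpha)$, where $C$ depends only on $\chi$. Hence the domain $\Omega=\{|y|<\tilde g(x)\}$ is smooth, strictly convex and as close to the disc in $C^2$ as we wish. By Lemma \ref{Lem2.dense} and Proposition \ref{Prop4.qm}, every large $\lambda$ lies within a fixed distance of each of its two spectra.
\end{proof}

\section{Inertial manifolds and spectral gaps}\label{s5}
In this section $\Omega\subset\R^d$ is any smooth bounded domain, and $x$ denotes its points. Let $0=\lambda_1<\lambda_2\le\dots$ be the Neumann eigenvalues and let $e_n$ be real orthonormal eigenfunctions. Under assumption \eqref{1.f}, system \eqref{1.rds} has a compact global attractor $\Cal A\subset H$, which is the union of all complete bounded trajectories, see \cite{Te}. We use a wide definition of an IM.

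\begin{Def}\label{Def5.IM}
A closed set $\mathbb M\subset H$ is an IM for \eqref{1.rds} if

1) it is positively invariant and attracts every bounded set at an exponential rate;

2) for every point of $\mathbb M$, there are a neighbourhood $U$ and a bounded linear operator $P$ of finite rank in $H$ such that
\begin{equation}\label{5.graph}
\|u-v\|_H\le C\|P(u-v)\|_H,\qquad u,v\in\mathbb M\cap U .
\end{equation}
\end{Def}

Property 1) implies that $\Cal A\subset\mathbb M$. Property 2) holds for every Lipschitz graph over a finite-dimensional subspace, spectral or not, and for every finite-dimensional $C^1$ submanifold. Theorem \ref{Th1.main} follows from Theorem \ref{Th1.gap} and the next criterion.

\begin{theorem}\label{Th5.main}
All systems \eqref{1.rds}, \eqref{1.f} in $\Omega$ have IMs if and only if \eqref{1.large} holds. If \eqref{1.large} fails, there is such a system whose attractor lies in no set with property 2) and contains two trajectories which never meet and satisfy \eqref{1.super}. If $f$ may depend on $x$, four equations suffice.
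\end{theorem}

We rely on the null controllability of the heat equation with Neumann conditions \cite{FI,FGGP}. It states that, for any time interval and any ball in $\Omega$, every initial state in $L^2(\Omega)$ can be steered to zero during that interval by a square integrable source supported in that ball. Fix a ball $\omega\Subset\Omega$.

\begin{lemma}\label{Lem5.control}
For every $n$ there is $y_n\in C^\infty(\R\times\overline\Omega)$ such that $\partial_{\mathbf n}y_n=0$, $y_n(s)=e_n$ for $s\le0$, $y_n(s)=0$ for $s\ge1$, and
$$
\sigma_n:=(\partial_s-\Delta-\lambda_n)y_n\in C_0^\infty\big((0,1)\times\omega\big).
$$
Moreover, $e_{n+1}$ and, if $n>1$, also $e_{n-1}$ have no zeros on the support of $\sigma_n$.
\end{lemma}
\begin{proof}
The eigenfunctions are analytic in $\Omega$, so there are balls $\omega_n'\Subset\omega_n\subset\omega$ such that $e_{n\pm1}\ne0$ in $\omega_n$. We steer the solution $e^{-\lambda_ns}e_n$ of the heat equation to zero by a source supported in $\Sigma:=[\frac13,\frac23]\times\overline{\omega_n'}$, and multiply the result by $e^{\lambda_ns}$. By local parabolic regularity, the function $y$ obtained in this way is smooth up to the boundary outside $\Sigma$. It remains to put $y_n:=(1-\varphi)y$, where $\varphi\in C_0^\infty((0,1)\times\omega_n)$ equals $1$ near $\Sigma$.
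\end{proof}

\begin{proof}[Proof of Theorem \ref{Th5.main}]
If \eqref{1.large} holds, an IM exists by \eqref{1.gap}. So we assume that, for some $L$,
\begin{equation}\label{5.nogap}
\gamma_n:=2L-(\lambda_{n+1}-\lambda_n)>0\qquad\text{for all }n .
\end{equation}

\emph{Step 1. Passing from $e_n$ to $e_{n+1}$.} Let $T_n\ge2$ and $\eb_n:=e^{-\gamma_nT_n/2}$. For $0\le s\le T_n$ we put
$$
v(s):=e^{-(\lambda_n+L)s}y_n(s-T_n+1),\quad
\tilde v(s):=\eb_ne^{-(\lambda_{n+1}-L)s}\big(e_{n+1}-y_{n+1}(s)\big).
$$
The pair $(v,\tilde v)$ starts at $(e_n,0)$ and ends at a positive multiple of $(0,e_{n+1})$. For $s\le1$ we have $v=e^{-(\lambda_n+L)s}e_n$, and for $s\ge T_n-1$ we have $\tilde v=\eb_ne^{-(\lambda_{n+1}-L)s}e_{n+1}$. Therefore
\begin{equation}\label{5.step}
\partial_sv=\Delta v-Lv+b\tilde v,\qquad \partial_s\tilde v=\Delta\tilde v+L\tilde v+\tilde bv,
\end{equation}
where
$$
b=\eb_n^{-1}e^{-\gamma_ns}\,\frac{\sigma_n(s-T_n+1,x)}{e_{n+1}(x)},\qquad
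\tilde b=-\eb_ne^{\gamma_ns}\,\frac{\sigma_{n+1}(s,x)}{e_n(x)} .
$$
By Lemma \ref{Lem5.control}, these coefficients belong to $C_0^\infty((0,T_n)\times\omega)$. They are supported in $s>T_n-1$ and in $s<1$ respectively. Hence
$$
\|b\|_{C^n}+\|\tilde b\|_{C^n}\le C_ne^{-\gamma_nT_n/2},
$$
where $C_n$ does not depend on $T_n$. Thus the constant matrix $\operatorname{diag}(-L,L)$ reverses the order of the two decay rates, and after that an arbitrarily small coupling is enough. We fix $T_n$ so large that
\begin{equation}\label{5.T}
T_n\ge e^{n^2},\qquad C_nT_n^ne^{-\gamma_nT_n/2}\le e^{-n^2}.
\end{equation}

\emph{Step 2. The cascade.} We define smooth functions $a(\tau)$ and $\nu(\tau)>0$ as follows. For $\tau\le0$ we set $a=0$ and $\nu=1$. On $[2n-1,2n]$, $n\ge1$, we set $a=(-1)^{n+1}L$ and $\nu=1/T_n$. On the remaining unit intervals we interpolate by a fixed monotone smooth step function. The solution of $\dot\tau=\nu(\tau)$, $\tau(0)=0$, is an increasing bijection of $\R$. It crosses $[2n-1,2n]$ during a time interval $[t_n,t_n+T_n]$. Consider the system
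\begin{equation}\label{5.lin}
\Dt w_1=\Delta w_1-aw_1+b_1w_2,\qquad \Dt w_2=\Delta w_2+aw_2+b_2w_1
\end{equation}
with Neumann conditions, where $a=a(\tau(t))$. On $[t_n,t_n+T_n]$ we let it be system \eqref{5.step} with $s=t-t_n$, where $v$ corresponds to $w_1$ for odd $n$ and to $w_2$ for even $n$. Outside these intervals we put $b_1=b_2=0$.

Let $w$ be the solution which equals $(e_1,0)$ for $t\le0$. Between the above intervals the system is diagonal and preserves the direction of each eigenfunction. So, by induction,
\begin{equation}\label{5.wn}
w(t_n)=c_n(e_n,0)\ \text{ for odd }n,\qquad w(t_n)=c_n(0,e_n)\ \text{ for even }n,
\end{equation}
where $c_n>0$. At every moment one component of $w$ is a non-zero multiple of an eigenfunction, so $w(t)\ne0$.

The coefficients of \eqref{5.lin} are bounded, so $\frac d{dt}\log\|w\|_{L^2}\le C$ for all $t$. Now let $t\ge t_n$ lie outside all intervals $[t_j,t_j+1]$ and $[t_j+T_j-1,t_j+T_j]$. Then $b_1=b_2=0$, and $w(t)$ involves only the $e_j$ with $j\ge n$. Hence $\frac d{dt}\log\|w\|_{L^2}\le L-\lambda_n$. The excluded intervals have density zero, since $T_j\to\infty$. Thus
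\begin{equation}\label{5.decay}
\lim_{t\to+\infty}t^{-1}\log\|w(t)\|_{L^2}=-\infty .
\end{equation}
By parabolic smoothing, $w$ is also bounded on $\R\times\overline\Omega$.

\emph{Step 3. The autonomous system.} We use $r:=(1+e^\tau)^{-1}\in(0,1)$ as a clock. It is strictly decreasing in $t$, so we may write
$$
\dot r=G_1(r),\qquad \dot a=G_2(r),\qquad b_i(t,x)=B_i(r,x),
$$
where $G_1=-r(1-r)\nu(\tau)$ and $G_2=a'(\tau)\nu(\tau)$. By \eqref{5.T}, for $\tau\in[2n-1,2n+1]$ the derivatives of $G_i$ and $B_i$ of order $j\le n$ in $(\tau,x)$ are at most $C_je^{-n^2}$. Each derivative in $r$ costs an extra factor $Ce^{2n}$. So all derivatives in $(r,x)$ tend to zero as $r\to0$, and the extensions by zero to $r\le0$ are smooth. For $r\ge\frac12$ we have $G_1=-r(1-r)$ and $G_2=B_i=0$, and we use these formulas for $r\ge1$ as well.

Now we regard $r$ and $a$ as unknown functions and consider the system
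\begin{equation}\label{5.aut}
\begin{aligned}
\Dt r&=\Delta r+G_1(r),&\qquad \Dt w_1&=\Delta w_1-aw_1+B_1(r,x)w_2,\\
\Dt a&=\Delta a+G_2(r),& \Dt w_2&=\Delta w_2+aw_2+B_2(r,x)w_1
\end{aligned}
\end{equation}
with Neumann conditions. It has two solutions
$$
u_1(t)=\big(r(t),a(\tau(t)),w(t)\big),\qquad u_2(t)=\big(r(t),a(\tau(t)),0\big),
$$
which are bounded on $\R\times\overline\Omega$. Their first two components are constant in space.

The dependence on $x$ can be removed at the price of more equations. Take a ball $\omega'$ with $\omega\Subset\omega'\Subset\Omega$ and a function $\varphi\in C_0^\infty(\Omega)$ equal to $1$ on $\overline{\omega'}$. The map $x\mapsto\varphi(x)(1,x)\in\R^{d+1}$ embeds $\overline{\omega'}$, and it sends $\overline\omega$ and $\overline\Omega\setminus\omega'$ to disjoint compact sets. Its Fourier series converges in $C^1(\overline\Omega)$, so some partial sum $Z(x)=\sum_{j\le N}Z_je_j(x)$ has the same two properties. Since $B_i$ vanishes for $x\notin\omega$, it follows that $B_i(r,x)=\widetilde B_i(r,Z(x))$ on $\R\times\overline\Omega$ for some smooth $\widetilde B_i$. We add to \eqref{5.aut} the equations
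$$
\Dt\zeta_j=\Delta\zeta_j+\lambda_j\zeta_j,\qquad j=1,\dots,N,
$$
replace $B_i(r,x)$ by $\widetilde B_i(r,\sum_jZ_j\zeta_j)$, and append the stationary components $\zeta_j=e_j$ to both solutions.

Finally, in either version we modify the nonlinearity outside a large ball containing the values of $u_1$ and $u_2$, so that it equals $-u$ for large $|u|$. Then $u_1$ and $u_2$ are complete bounded trajectories, and so they lie on the attractor.

\emph{Step 4. Absence of an IM.} Relation \eqref{1.super} is \eqref{5.decay}. Suppose that $\Cal A$ lies in a set $\mathbb M$ with property 2). As $n\to\infty$ through odd values, $u_1(t_n)$ and $u_2(t_n)$ converge to the same point of $\Cal A$, at which $r=0$, $a=L$ and $w=0$. By \eqref{5.wn}, their normalized differences are orthonormal. So any bounded operator of finite rank sends these differences to a sequence tending to zero. This contradicts \eqref{5.graph} and completes the proof.
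\end{proof}

\begin{rem}\label{Rem5.form}
The example also excludes reductions which do not come from a manifold. Two different solutions of a Lipschitz ODE approach each other at most exponentially. So, by \eqref{1.super}, no injective H\"older continuous map $\Cal A\to\R^N$ takes the trajectories on the attractor to solutions of such an ODE.
\end{rem}

\begin{rem}\label{Rem5.open}
Only two short arcs of the boundary enter Proposition \ref{Prop4.qm}, and the rest of the domain is arbitrary. These arcs are, however, very special, and our results say nothing about generic or analytic domains, or about the disc itself. Theorem \ref{Th5.main} uses both the presence of several components and the fact that constants satisfy the Neumann condition. For scalar equations and for Dirichlet conditions, Theorem \ref{Th1.gap} shows that \eqref{1.gap} fails for all $n$ when $L$ is large, but we do not prove that an IM may be absent.
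\end{rem}

\end{document}
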